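# Orbits of multiplicative triples and logarithmic Fourier uniformity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Klurman and Mangerel classified the pairs of unimodular completely multiplicative functions for which $(f_1(n),f_2(n+1))$ is not dense in the torus. We solve the corresponding problem for three functions. We also determine the set of limit points in every case, and show that each neighbourhood of a limit point is visited with positive upper logarithmic density. The analogous density statement for four functions is false. The main new ingredient is a proof of the logarithmically averaged Fourier uniformity conjecture for these functions, in intervals whose length grows arbitrarily slowly.

## 1. Introduction

Let $\mathbb T$ be the unit circle and $\mathcal M$ the group of completely multiplicative functions $\mathbb N\to\mathbb T$. Write $e(x)=e^{2\pi ix}$ and $\mathbb E^{\log}_{n\le Y}a(n)=(\log Y)^{-1}\sum_{n\le Y}a(n)/n$.

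### Previous results

Settling an amended conjecture of Daróczy and Kátai, Klurman and Mangerel [KM] determined when $(f_1(n),f_2(n+1))$ is dense in $\mathbb T^2$. The strongest later version I know is due to Tardy [Tar]. Outside the same exceptions, every nonempty open set is visited with positive upper logarithmic density, and "upper" cannot be replaced by "lower". Quotients $f(an+b)/f(cn+d)$ are studied in [CMT] and [L].

All these results concern two values. The underlying input is Tao's two-point correlation theorem [T], recently extended to ordinary averages in [O]. For more values, Tao and Teräväinen [TT] proved that logarithmic correlations vanish unless the product of the functions weakly pretends to be a character. This does not cover $f(n)f(n+1)^{-2}f(n+2)$, which arises already for the orbit $(f(n),f(n+1),f(n+2))$.

### New results

Fix distinct integers $b_1,b_2,b_3\ge0$ and any $f_1,f_2,f_3\in\mathcal M$. Put
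$$\xi(n)=\big(f_1(n+b_1),f_2(n+b_2),f_3(n+b_3)\big).$$
An *obstruction* consists of a nonempty set $I\subseteq\{1,2,3\}$, an integer $k\ge1$, a finite set $S$ of primes, and real numbers $u_j$ ($j\in I$), such that
$$f_j(p)^k=p^{iu_j}\quad(j\in I,\ p\notin S),\qquad |S|+\dim_{\mathbb Q}\langle u_j:j\in I\rangle<|I|.$$

**Theorem 1.** *The following are equivalent.*

1. *The sequence $\xi(n)$ is dense in $\mathbb T^3$.*
2. *For every nonempty open $U\subseteq\mathbb T^3$, the set $\{n:\xi(n)\in U\}$ has positive upper logarithmic density.*
3. *There is no obstruction.*

Taking $f_3(p)=e(\sqrt2)$ for all $p$ recovers the main theorems of [KM] and [Tar]. For a single function, $(f(n),f(n+1),f(n+2))$ fails to be dense exactly when some positive power of $f$ equals $p^{iu}$ at all primes but at most one, or equals $1$ at all primes but at most two.

We can also describe the limit set when it is not the whole torus. Call $g\in\mathcal M$ *exact* if $g(p)=\chi(p)p^{it}$ for all large $p$, for some Dirichlet character $\chi$ and real $t$. Define $k_j\ge0$ by $\{m:f_j^m\text{ is exact}\}=k_j\mathbb Z$. Write $f_j(n)^{k_j}=\rho_j(n)n^{it_j}$, where $\rho_j$ agrees with a character at large primes. Set
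$$\Sigma=\overline{\{(\rho_j(n+b_j)x^{it_j})_{j\le3}:n\in\mathbb N,\ x>0\}},\qquad \Lambda=\{w\in\mathbb T^3:(w_j^{k_j})_{j\le 3}\in\Sigma\}.$$

**Theorem 2.** *The set of limit points of $\xi(n)$ is $\Lambda$. Every open set meeting $\Lambda$ is visited with positive upper logarithmic density.*

Section 6 shows that the implication (3)⇒(2) fails for four functions.

To state the analytic input, let $\mathbb D(f,g;Y)^2=\sum_{p\le Y}(1-\Re f(p)\overline{g(p)})/p$. A function $f$ is *pretentious* if $\mathbb D(f,\chi n^{it};\infty)<\infty$ for some $\chi,t$. It is *non-pretentious along* $Y_\nu\to\infty$ if $\inf_{|t|\le Y_\nu^2}\mathbb D(f,\chi n^{it};Y_\nu)\to\infty$ for every $\chi$.

**Theorem 3.** *If $f\in\mathcal M$ is non-pretentious along $(Y_\nu)$, then*
$$\lim_{H\to\infty}\limsup_{\nu\to\infty}\ \mathbb E^{\log}_{x\le Y_\nu}\ \sup_{\alpha}\Big|\frac1H\sum_{x<n\le x+H}f(n)e(\alpha n)\Big|=0 .$$

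For the Liouville function this is the logarithmically averaged Fourier uniformity conjecture. Such cancellation at scale $X$ was known for $H\ge X^\theta$ [MRT2] and, after several improvements, for $H\ge\exp((\log X)^{2/5+\varepsilon})$ (Pilatte [P]). Under GRH it was known for $H\ge(\log X)^{\psi(X)}$ with $\psi\to\infty$ (Walsh [W]). Those results hold for ordinary averages, whereas ours uses logarithmic averaging.

**Corollary 4.** *Let $g_1,g_2,g_3$ be $1$-bounded multiplicative functions, one of which lies in $\mathcal M$ and is non-pretentious along $(Y_\nu)$. Then, for every periodic $\phi$,*
$$\mathbb E^{\log}_{n\le Y_\nu}\phi(n)g_1(n+b_1)g_2(n+b_2)g_3(n+b_3)\to0 .$$

### Quoted results

Besides classical tools, we use three results.

**(A)** [MRT2, Theorem 1.4]. Let $0<\theta<1/2$ and $\delta>0$, and let $f$ be $1$-bounded and multiplicative. Suppose
$$\int_X^{2X}\sup_\alpha\Big|\sum_{x<n\le x+X^\theta}f(n)e(\alpha n)\Big|dx\ge\delta X^{1+\theta}.$$
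Then $\mathbb D(f,\chi n^{it};X)\ll_{\delta,\theta}1$ for some $|t|\le X^2$ and some $\chi$ of modulus $O_{\delta,\theta}(1)$.

**(B)** [TT, Theorem 1.2(i)]. Let $g_j$ be $1$-bounded and multiplicative. If $c(a)=\lim_\nu\mathbb E^{\log}_{n\le Y_\nu}\prod_jg_j(n+ab_j)$ exists for all $a\in\mathbb Z$, then $c$ is a uniform limit of periodic functions.

**(C)** Fix $\chi$ and $C$. If $Y$ is large, $|t|\le Y^C$ and $\mathbb D(1,\chi n^{it};Y)\le C$, then $\chi$ is principal and $t\ll_{\chi,C}1/\log Y$. This is a standard consequence of the Vinogradov–Korobov bound.

### Method

We show that Fourier bias on intervals of length $H$ persists on much longer intervals. The losses are summable, so we can iterate until (A) applies.

As in [MRT2], [W] and [P], we lift local frequencies through multiplication by primes. Lifting requires the primes to be small compared with the interval. The new step removes this restriction. Using an orthogonal decomposition of Hoeffding–Efron–Stein type [ES], we rewrite the structured part of $f$ in terms of dilates of its iterated lifts. Any two terms share a large common dilation, which cancels in their inner product. The idea of using products of many small primes to reach larger primes comes from [MR].

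## 2. Waves and lifts

Until the end of the proof of Proposition 9, fix $f\in\mathcal M$, a sufficiently large integer $K$, and $H,X$ with
$$K\le(\log H)^{1/10},\qquad H^{K^3}\le X. \tag{1}$$
Put $Z=H^{1/K}$ and $\eta=\exp(-\sqrt{\log H})$. As $K\to\infty$ we have $e^{K^2}=\eta^{-o(1)}$ and $\eta^{-K}=Z^{o(1)}$. Implied constants are absolute.

For finitely supported functions on $\mathbb N$, write
$$\int\Phi=\frac1{\log X}\sum_n\frac{\Phi(n)}n,\qquad\langle\Phi,\Psi\rangle=\int\Phi\overline\Psi,\qquad\|\Phi\|^2=\langle\Phi,\Phi\rangle.$$
Apart from test functions, all our functions arise from functions supported in $(X,X^2]$ by $O(K)$ dilations by primes at most $H^K$. We therefore assume in the lemmas that the given functions are supported in $[X^{2/3},X^{5/2}]$. All sums may then be restricted to $(X^{1/2},X^3]$, which has measure $O(1)$.

### Waves

An *$h$-wave* is a function $G$ with real *breakpoints* $0<x_0<\dots<x_r$ such that:

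- $\sum_j1/x_j\le(\log X)/h$;
- $G(n)=c_je(\alpha_jn)$ on $(x_{j-1},x_j]$, with $|c_j|\le1$;
- $G=0$ outside $(x_0,x_r]$.

Let $\mathcal W(h)$ be the convex hull of the $h$-waves, and put
$$\|\Phi\|_{[h]}=\sup_{G\in\mathcal W(h)}|\langle\Phi,G\rangle|.$$
The classes $\mathcal W(h)$ decrease with $h$, and $\|\Phi\|_{[h]}\ll\|\Phi\|$. If $G,G'\in\mathcal W(h)$, then $G\overline{G'}\in\mathcal W(h/2)$ and $G(d\,\cdot)\in\mathcal W(h/d)$.

We often partition $(X^{1/2},X^3]$ into intervals, called *blocks*, of length $\asymp\ell\le X^{1/4}$. The weight $1/n$ is constant on each block up to a factor $1+O(X^{-1/4})$. The blocks containing a breakpoint of a given $h$-wave have total measure $O(\ell/h)$. Conversely, if all blocks have length at least $\ell$, then a function of the form $ce(\alpha n)$, $|c|\le1$, on each block is an $(\ell/3)$-wave.

### Dilations

A *range* is the set of primes in an interval $(P,2^jP]\subseteq[Z,H^K]$ with $j\ge1$. It is *dyadic* if $j=1$. Put $\mathcal L=\sum1/p$, summed over the range, so that $\mathcal L\gg1/\log P$. A random prime from the range equals $p$ with probability $1/(p\mathcal L)$. Define
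$$D_d\Phi(n)=\overline{f(d)}\,\Phi(dn),\qquad A=\mathbb E_pD_p .$$
The adjoint of $D_p$ is $D_p^*\Phi(n)=f(p)\,p1_{p\mid n}\Phi(n/p)$. For distinct primes $p,q$, the operators $D_q$ and $D_p^*$ commute, so $\langle D_p^*\Phi,D_q^*\Phi\rangle=\langle D_q\Phi,D_p\Phi\rangle$. Also $\|D_p^*\Phi\|^2=p\|\Phi\|^2$. Expanding the square gives
$$\|A^*\Phi\|^2\le\|A\Phi\|^2+\|\Phi\|^2/\mathcal L. \tag{2}$$

In the first lemma, $d$ may be much larger than the length of the waves.

**Lemma 5.** *Let $d$ be a product of at most $K$ independent random primes from a range. For $G,G'\in\mathcal W(2Z)$,*
$$\mathbb E\langle D_dG,D_dG'\rangle=\langle G,G'\rangle+O(\eta).$$
*In particular $\|AG\|^2\le\|G\|^2+O(\eta)$.*

*Proof.* Put $w(n)=\mathbb E(d1_{d\mid n}-1)$. It suffices to show that $\int\Phi w\ll\eta$ for every $Z$-wave $\Phi$.

Let $\mathbf M$ denote the mean of a periodic function, and let $d_1,\dots,d_4$ be independent copies of $d$. Then
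$$\mathbf M(w+1)^4=\mathbb E\frac{d_1d_2d_3d_4}{\operatorname{lcm}(d_1,\dots,d_4)}\le(1+4K/\mathcal L)^{4K}=Z^{o(1)}.$$
To see the inequality, reveal the primes one at a time. A prime contributes a factor at most $p$ if it repeats an earlier prime $p$, which has probability $1/(p\mathcal L)$. Otherwise it contributes $1$.

Let $\ell=\lfloor Z^{1/2}\rfloor$, and let $a_1,\dots,a_4\in[1,\ell]$ be distinct. A product of some of the functions $d_j1_{d_j\mid n+a_j}$ has mean $1$ if the $d_j$ involved are pairwise coprime, and mean $0$ otherwise. Hence
$$\mathbf M\prod_jw(n+a_j)\ll\Pr(d_1,\dots,d_4\text{ are not pairwise coprime})\ll Z^{-1/2}.$$
Since $d\le X^{1/K}$, these means agree with the logarithmic averages over $(X^{1/2},X^3]$ up to $O(X^{-1/4})$.

Put $S(x)=\sup_\alpha|\ell^{-1}\sum_{a\le\ell}w(x+a)e(\alpha a)|$. Squaring the sum and applying Cauchy–Schwarz gives
$$S(x)^4\le2\ell^{-3}\sum_{a_1+a_2=a_3+a_4}\prod_jw(x+a_j).$$
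Only $O(\ell^2)$ of these quadruples have a repeated entry. Thus $\int S^4\ll Z^{-1/2+o(1)}$.

Now average $\int\Phi w$ over shifts by $a\le\ell$, at a cost $O(X^{-1/4})$. The windows $(x,x+\ell]$ without a breakpoint of $\Phi$ contribute at most $\int S$. The other $x$ have measure $O(\ell/Z)$, and contribute $O(Z^{-1/4+o(1)})$ by Cauchy–Schwarz. The total is $O(Z^{-1/8+o(1)})=O(\eta)$. ∎

**Lemma 6.** *Let $P$ be large, let $N$ be the number of primes in $(P,2P]$, and let $0<\tau\le P^{-3}$. For each such prime let $C_p$ be a coset of $\frac1p\mathbb Z/\mathbb Z$ in $\mathbb R/\mathbb Z$. One can choose $\theta_p\in C_p$ so that, for every $\beta$, only $O(N^{2/3})$ primes $p$ have a point of $C_p\setminus\{\theta_p\}$ within $\tau$ of $\beta$.*

*Proof.* Call $\beta$ *popular* if at least $N^{2/3}$ of the cosets come within $\tau$ of it. Let $\beta_1,\dots,\beta_t$ be a maximal $10\tau$-separated set of popular points.

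Nonzero fractions modulo $1$ with distinct prime denominators in $(P,2P]$ are at least $1/(4P^2)$ apart. If $C_p$ comes within $\tau$ of both $\beta_j$ and $\beta_k$, with $j\ne k$, then $\beta_j-\beta_k$ is within $2\tau$ of a nonzero fraction $a/p$. Each pair $j\ne k$ therefore has at most one such $p$. Inclusion–exclusion gives $N\ge sN^{2/3}-s^2$ for all $s\le t$, and so $t\le2N^{1/3}$.

Mark all points within $11\tau$ of some $\beta_j$. If $C_p$ has two marked points, then some $\beta_j-\beta_k$ is within $22\tau$ of a nonzero fraction $a/p$. This happens for at most $t^2$ primes.

Choose $\theta_p$ to be marked whenever possible. The conclusion is trivial for unpopular $\beta$. For popular $\beta$, every point within $\tau$ of $\beta$ is marked, so each prime being counted has two marked points. ∎

**Lemma 7 (lifting).** *Fix a range with endpoints $P<Y$ and operator $A$. Every $G\in\mathcal W(h)$, where $Y^{20}\le h\le X^{1/10}$, has a lift $G^+\in\mathcal W(\eta hP)$ with the following properties.*

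*(a) $\|A^*G-G^+\|_{[Y^{10}]}\ll\eta$.*

*(b) Let $d$ be a product of at most $K$ independent random primes from any range contained in $[1,Y]$. If always $h/d\ge Y^{20}$, then*
$$\mathbb E\|D_dG^+-(D_dG)^+\|^2\ll K^2\eta.$$

*(c) If $h\ge Y^{21}$ and $G,G'\in\mathcal W(h)$, then*
$$\langle G^+,G'^+\rangle=\langle AG,AG'\rangle+O(K\sqrt\eta).$$

*Proof.* We first construct $G^+$ satisfying (a) and
$$\mathbb E_r\|A^*D_rG-D_rG^+\|_{[Y^{10}]}\ll\eta, \tag{3}$$
where $r$ is a random prime from any range in $[1,Y]$. By convexity, we may assume for this purpose that $G$ is a wave and both ranges are dyadic, keeping $Y$ fixed. Let the ranges of $p$ and $r$ contain $N$ and $N'$ primes respectively.

*Construction.* Take blocks $I$ of length $\asymp\eta hP$ and at least $3\eta hP$. If $I/p$ contains no breakpoint of $G$, then
$$f(p)G(n/p)=c_pe(\theta_pn)\qquad(n\in I,\ p\mid n),$$
where $\theta_p$ may be changed by any multiple of $1/p$. Otherwise set $c_p=0$ and use an arbitrary coset. For each $p$, the blocks of this second kind have measure $O(\eta)$.

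On each block choose the representatives $\theta_p$ by Lemma 6, with $\tau=2Y^{-5}$. Put $G_p(n)=c_pe(\theta_pn)$ for all $n\in I$, and let $G^+=\mathbb E_pG_p$. Then $G^+\in\mathcal W(\eta hP)$.

*Proof of (a) and (3).* Let $\phi_r$ be arbitrary $Y^{10}$-waves. We allow $r=1$, which corresponds to (a). The terms $p=r$ contribute $O(1/N)$. For $p\ne r$,
$$\langle D_p^*D_rG-D_rG_p,\phi_r\rangle=\overline{f(r)}\int(pr1_{pr\mid n}-r1_{r\mid n})G_p(n)\overline{\phi_r(n/r)}+O(\eta).$$
Subdivide the blocks $I$ into blocks $J$ of length $\asymp Y^8$. For each $r$, outside blocks of total measure $O(Y^{-2})$, the function $\phi_r(n/r)$ is a multiple of a single phase $e(\beta_rn)$ on $J$. On the exceptional blocks choose $\beta_r$ arbitrarily.

Fix $J$. The mean of the integrand over $J$ is always $O(1)$. We have
$$pr1_{pr\mid n}-r1_{r\mid n}=\sum_{a\not\equiv0\ (p)}\ \sum_{b\ (r)}e\big((a/p+b/r)n\big).$$
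Summing geometric series, the mean over a non-exceptional $J$ is $O(1/Y)$ unless
$$\theta_p+a/p+b/r\ \text{ is within }Y^{-5}\text{ of }\beta_r\pmod1\quad\text{for some }a\not\equiv0\ (p)\text{ and some }b. \tag{4}$$
For $r=1$, Lemma 6 shows that (4) holds for $O(N^{2/3})$ primes $p$. This proves (a).

For (3), form a bipartite graph by joining $p$ to $r\ne p$ when (4) holds, and fix a label $(a,b)$ on each edge. Suppose $p\ne p'$ have two common neighbours $r\ne r'$. The alternating sum of the four relations (4) is a rational number with denominator dividing $pp'rr'\le Y^4$. It lies within $4Y^{-5}$ of an integer, so it is an integer. Hence the labels $(a,b),(a',b')$ of the edges $(p,r),(p',r)$ satisfy $b\equiv b'\pmod r$. It follows that $\theta_p+a/p$ is within $\tau$ of $\theta_{p'}+a'/p'$. For fixed $(p',r)$, Lemma 6 allows only $O(N^{2/3})$ such $p$.

The number of triples $(p,p',r)$ with $r$ joined to both $p$ and $p'$ is therefore $O(NN'+N^2+N^{5/3}N')$. The first two terms count $p=p'$ and pairs with only one common neighbour. By Cauchy–Schwarz, the edge density is $O(N'^{-1/2}+N^{-1/6})=O(\eta)$. This proves (3).

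*Proof of (b).* Return to general ranges and general $G$. Put $\Delta_r=D_rG^+-(D_rG)^+$. By (3), and by (a) applied to $D_rG$, we have $\mathbb E\|\Delta_r\|_{[Y^{10}]}\ll\eta$. Since $\Delta_r\in2\mathcal W(Y^{10})$, testing it against itself gives $\mathbb E\|\Delta_r\|^2\ll\eta$.

For $d=r_1\cdots r_k$, put $G_{(j)}=D_{r_1\cdots r_j}G$. Then
$$D_dG^+-(D_dG)^+=\sum_{j=1}^kD_{r_{j+1}\cdots r_k}\big(D_{r_j}G_{(j-1)}^+-G_{(j)}^+\big).$$
By Lemma 5 and the case just proved, each term has expected squared norm $O(\eta)$. This gives (b).

*Proof of (c).* Apply (a), then (b), then (a). With errors $O(K\sqrt\eta)$,
$$\langle G^+,G'^+\rangle\approx\mathbb E_p\langle G,D_pG'^+\rangle\approx\mathbb E_p\langle G,(D_pG')^+\rangle\approx\mathbb E_p\langle G,A^*D_pG'\rangle=\langle AG,AG'\rangle.\qquad∎$$

**Lemma 8.** *Let $q$ be a random prime from a dyadic range $(Q,2Q]$ with $Q\ge H$. If $\psi\in\mathcal W(HQ)$, then*
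$$\mathbb E\|D_q\psi\|_{[H]}\le\|\psi\|_{[Q]}+O(\eta).$$

*Proof.* Use blocks $J$ of length $\asymp QH^{1/2}$. On each block discard those constituent waves of $\psi$ that have a breakpoint there. For a test wave $\phi_q$, also discard the blocks containing a breakpoint of $\phi_q(\cdot/q)$. The cost is $O(H^{-1/2})$.

On $J$ we now have $\psi(n)=\sum_\alpha c_\alpha e(\alpha n)$ with $\sum|c_\alpha|\le1$. It suffices to prove
$$\mathbb E_q\sup_\beta\big|\mathbb E_{n\in J}\,q1_{q\mid n}\psi(n)e(-\beta n)\big|\le\sup_\beta\big|\mathbb E_{n\in J}\psi(n)e(-\beta n)\big|+O(\eta), \tag{5}$$
because the optimal phases on the right assemble into a $Q$-wave.

Put $\kappa=H^{-1/4}$. Let $\Delta_q$ be the sum of $|c_\alpha c_{\alpha'}|$ over the pairs for which $\alpha-\alpha'$ is within $2\kappa/Q$ of a fraction $a/q$ with $q\nmid a$. These fractions are $1/(4Q^2)$-separated as $q$ varies, so each pair is counted for $O(\kappa Q)$ primes. Thus $\mathbb E\Delta_q\ll\kappa\log Q$.

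Fix $q$ and $\beta$. For $a$ modulo $q$, let $s_a$ be the sum of $|c_\alpha|$ over $\alpha$ within $\kappa/q$ of $\beta+a/q$. Shifting $\beta$ by a multiple of $1/q$ does not change the mean on the left of (5), so assume that $s_0$ is the largest. With $s=\sum_as_a$,
$$(s-s_0)^2\le s^2-\sum_as_a^2\le\Delta_q .$$
If $\alpha$ is counted in $s_0$, the means over $J$ of $q1_{q\mid n}e((\alpha-\beta)n)$ and $e((\alpha-\beta)n)$ differ by $O(\kappa)$. If $\alpha$ is counted in no $s_a$, both means are $O(\kappa^{-1}H^{-1/2})=O(\kappa)$. The remaining $\alpha$ contribute $O(\sqrt{\Delta_q})$. Averaging over $q$ proves (5). ∎

## 3. From short intervals to long intervals

Let $F=f1_{(X,X^2]}$.

**Proposition 9.** *Under (1),*
$$\|F\|_{[H]}\le\|F\|_{[H^{\sqrt K}]}+O\big((\log K)^{-1/8}\big).$$

*Proof.* Put $\varepsilon=(\log K)^{-1/2}$. We write $\simeq$ for equality up to $O(e^{O(K^2)}\sqrt\eta)$. Such errors are smaller than any fixed power of $\varepsilon$. We apply the lemmas to multiples of $\mathcal W(h)$ by homogeneity.

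Let $\mathcal P(a,b)$ be the largest range with lower endpoint $H^{K^a}$ and upper endpoint at most $H^{K^b}$. We use
$$\mathcal P_0=\mathcal P(-0.1,-0.05),\qquad\mathcal P_1=\mathcal P(0.5,0.6),\qquad\mathcal P_2=\mathcal P(0.7,0.8),$$
with operators $A_0,A_1,A_2$. Each has $\mathcal L\gg\varepsilon^{-2}$. Since $D_pF=f1_{(X/p,X^2/p]}$, we have $\|A_jF-F\|\ll1/K$. By (2),
$$\|A_j^*F-F\|^2\le\|A_jF-F\|^2+\|F\|^2/\mathcal L.$$
Therefore
$$\|A_jF-F\|+\|A_j^*F-F\|\ll\varepsilon. \tag{6}$$

**Step 1: a structured approximation to $F$.** Let $e_j$ be the infimum of $\|F-g\|^2$ over $g\in4^{Kj}\mathcal W(H^{2^{-j}})$. These numbers decrease and lie in $[0,2]$. So $e_j-e_{j+1}\ll\varepsilon^2$ for some $0\le j\le(\log K)/100$.

Choose $g$ in the $j$th class with $\|F-g\|^2\le e_j+\varepsilon^2$. Restrict it to $(X,X^2]$, which can only reduce this distance. Then $\|g\|\ll1$ and $g\in M\mathcal W(h)$, where
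$$M=4^{Kj}\le e^{K^2},\qquad h=\tfrac12H^{2^{-j}}\ge H^{K^{-0.01}}.$$
If $\phi\in3^KM\mathcal W(h^{3/4})$ and $|z|=\varepsilon$, then $g+z\phi$ lies in the next class. Thus $\|F-g-z\phi\|^2\ge\|F-g\|^2-O(\varepsilon^2)$. Choosing the argument of $z$ gives
$$\langle F-g,\phi\rangle\ll\varepsilon\qquad\text{if }\phi\in3^KM\mathcal W(h^{3/4})\text{ and }\|\phi\|\ll1. \tag{7}$$
In particular, restricting test waves to $(X,X^2]$ shows that $\|F-g\|_{[H]}\ll\varepsilon$.

By Lemma 5, (7) applies to $A_0g$. Together with (6), it gives
$$\langle g,A_0g\rangle=\langle F,A_0g\rangle+O(\varepsilon)=\langle F,g\rangle+O(\varepsilon)=\|g\|^2+O(\varepsilon).$$
Hence some dyadic subrange $(P,2P]$ of $\mathcal P_0$, with operator $A$, satisfies $\Re\langle g,Ag\rangle\ge\|g\|^2-O(\varepsilon)$. Since $\|Ag-g\|^2\ge0$, we obtain
$$\|Ag\|^2\ge\|g\|^2-O(\varepsilon),\qquad H^{K^{-0.1}}\le P\le h^{1/100}. \tag{8}$$

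**Step 2: rewriting $g$ in terms of high lifts.** Using the range $(P,2P]$, put $g_0=g$ and $g_{t+1}=g_t^+$ for $t<K$. Since $(\eta/2)^K\ge1/P$,
$$D_dg_t\in M\mathcal W(P^{99+t-s})\quad\text{if $d$ is a product of $s\le t$ primes in }(P,2P]. \tag{9}$$
Let $m_t=\|g_t\|^2$. Lemma 7(c) and (8) give $m_0-m_1\le O(\varepsilon)$.

Take independent random primes $p_1,\dots,p_K$ from this range. For $T\subseteq\{1,\dots,K\}$, put
$$d_T=\prod_{j\in T}p_j,\qquad V_T=D_{d_T}g_{|T|}.$$
We claim that
$$\mathbb E\langle V_T,V_{T'}\rangle\simeq m_{|T\cup T'|}. \tag{10}$$
Put $a=|T\setminus T'|$ and $b=|T'\setminus T|$. Lemma 5 removes the common dilation by $d_{T\cap T'}$. By independence, the left side of (10) is then $\simeq\langle A^ag_{|T|},A^bg_{|T'|}\rangle$. Lemma 7(a),(b) give
$$\langle A^sg_t,A\phi\rangle\simeq\langle A^sg_{t+1},\phi\rangle\qquad(s\le t<K,\ \phi\in M\mathcal W(P^{99})).$$
Applying this $b$ times yields $\langle A^ag_{|T\cup T'|},g_{|T'|}\rangle$. Applying it $a$ more times, with the two arguments interchanged, proves (10).

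Now define
$$w_S=\sum_{T\supseteq S}(-1)^{|T\setminus S|}V_T,\qquad\mu(S)=\sum_{T\supseteq S}(-1)^{|T\setminus S|}m_{|T|}.$$
Möbius inversion gives $g=V_\varnothing=\sum_Sw_S$ and $m_{|T|}=\sum_{S\supseteq T}\mu(S)$. Substituting the latter identity into (10) and summing the alternating signs gives
$$\mathbb E\langle w_S,w_{S'}\rangle\simeq1_{S=S'}\,\mu(S).$$
Thus $\mu(S)\ge0$ up to a negligible error. Also $\sum_S\mu(S)=m_0$, and $\sum_{S\ni j}\mu(S)=m_1$ for each $j$. Hence
$$\sum_S(K-|S|)\mu(S)=K(m_0-m_1).$$
By Markov's inequality, $g^\sharp=\sum_{|S|\ge2K/3}w_S$ satisfies
$$\mathbb E\|g-g^\sharp\|^2\ll\varepsilon,\qquad g^\sharp=\sum_{|T|\ge2K/3}c_TD_{d_T}g_{|T|},\qquad\sum_T|c_T|\le3^K. \tag{11}$$
The coefficients $c_T$ are deterministic.

**Step 3: lifting by large primes.** Fix $j\in\{1,2\}$. Let $Q<Y$ be the endpoints of $\mathcal P_j$, and denote lifts for this range by $\uparrow$. By (8), $Y\le P^{K/100}$. So (9) allows us to define
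$$\psi^\sharp=\sum_Tc_TD_{d_T}g_{|T|}^\uparrow\in3^KM\mathcal W(Q).$$
We claim that
$$\mathbb E\|A_jg^\sharp\|^2\simeq\mathbb E\langle g^\sharp,A_j\psi^\sharp\rangle\simeq\mathbb E\|\psi^\sharp\|^2. \tag{12}$$
Expand all three expressions and fix a pair $T,T'$. Put
$$G=D_{d_{T\setminus T'}}g_{|T|},\quad G'=D_{d_{T'\setminus T}}g_{|T'|},\quad R=D_{d_{T\setminus T'}}g_{|T|}^\uparrow,\quad R'=D_{d_{T'\setminus T}}g_{|T'|}^\uparrow.$$
The key point is that $|T\cap T'|\ge K/3$. By (9), all four functions therefore lie in $M\mathcal W(P^{K/3})\subseteq M\mathcal W(Y^{30})$. They are independent of the primes indexed by $T\cap T'$.

Since $A_j$ commutes with dilations, Lemma 5 removes the common dilation by $d_{T\cap T'}$. Up to negligible errors, the three terms become
$$\mathbb E\langle A_jG,A_jG'\rangle,\qquad\mathbb E\langle A_j^*G,R'\rangle,\qquad\mathbb E\langle R,R'\rangle.$$
Each is $\simeq\mathbb E\langle G^\uparrow,G'^\uparrow\rangle$. For the first use Lemma 7(c), for the second use (a) and (b), and for the third use (b). This proves (12).

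Expanding the square and using (2) and (12), we obtain
$$\mathbb E\|A_j^*g^\sharp-\psi^\sharp\|^2\ll\varepsilon^2.$$
By (9), Lemma 5 applies to $g-g^\sharp$. With (2) and (11), it gives $\mathbb E\|A_j^*(g-g^\sharp)\|^2\ll\varepsilon$. Thus $\psi_j=\mathbb E\psi^\sharp\in3^KM\mathcal W(Q)$ satisfies
$$\|A_j^*g-\psi_j\|\ll\varepsilon^{1/2}. \tag{13}$$

**Step 4: conclusion.** By Lemma 5 and (2), both $\|A_jg\|^2$ and $\|A_j^*g\|^2$ are at most $\|g\|^2+O(\varepsilon^2)$. In particular $\|\psi_j\|\ll1$, so (7) applies to $\psi_j$. By (6), (7) and (13), with errors $O(\varepsilon^{1/2})$,
$$\langle g,A_j^*g\rangle\approx\langle g,\psi_j\rangle\approx\langle F,\psi_j\rangle\approx\langle A_jF,g\rangle\approx\|g\|^2 .$$
Consequently, for $j=1,2$,
$$\|g-A_jg\|+\|g-A_j^*g\|+\|g-\psi_j\|\ll\varepsilon^{1/4}.$$
Lemma 5 applied to $g-\psi_2$ now gives $\|g-A_1\psi_2\|\ll\varepsilon^{1/4}$.

Put $L=H^{\sqrt K}$. Lemma 8 applies to $\psi_2$ on each dyadic subrange of $\mathcal P_1$. Therefore
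$$\|F\|_{[H]}\le\|A_1\psi_2\|_{[H]}+O(\varepsilon^{1/4})\le\|\psi_2\|_{[L]}+O(\varepsilon^{1/4})\le\|F\|_{[L]}+O(\varepsilon^{1/4}).$$
The first and last inequalities use $\|F-g\|_{[L]}\le\|F-g\|_{[H]}\ll\varepsilon$. ∎

**Proof of Theorem 3.** Let $R$ be large and $\theta=e^{-R}$. We first show that
$$\|F\|_{[H]}\le\|F\|_{[X^\theta]}+O(R^{-1/8})\qquad(e^{e^R}\le H\le X^\theta). \tag{14}$$
Put $s=\log\log H$, $S=\log\log X$ and $\sigma=\min(s,S-s)\ge R$. Then $K=\lfloor e^{\sigma/10}\rfloor$ satisfies (1). Proposition 9 increases $s$ by at least $\sigma/21$, at a cost $O(\sigma^{-1/8})$.

Repeat until $s\ge S-R$. The values of $\sigma$ grow geometrically while $s\le S/2$, and decrease geometrically afterwards. The costs therefore sum to $O(R^{-1/8})$. This proves (14).

Fix $j\ge1$ and take $X=Y_\nu^{2^{-j}}$. Apply (A), with exponent $\theta/4$, at each dyadic scale in $(X,X^2]$. Extending the distance from such a scale to $Y_\nu$ changes it by $O_j(1)$. So our hypothesis shows that the normalised integral in (A) is $o(1)$, uniformly over these scales. The windows containing a breakpoint of an $X^\theta$-wave have measure $O(X^{-\theta/2})$. Hence $\|F\|_{[X^\theta]}\to0$ as $\nu\to\infty$.

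For each $a$ modulo $H$, the optimal phases on the intervals $(x,x+H]$ with $x\equiv a$ form an $(H/3)$-wave. Averaging over $a$ gives
$$\frac1{\log X}\sum_{X<x\le X^2}\frac1x\sup_\alpha\Big|\frac1H\sum_{x<n\le x+H}f(n)e(\alpha n)\Big|\le\|F\|_{[H/3]}+o(1).$$
By (14), the right side is $O(R^{-1/8})+o(1)$ for every fixed $H\ge3e^{e^R}$. Finally, the intervals $(X,X^2]$ with $j\le J$ cover all but a proportion $2^{-J}+o(1)$ of $[1,Y_\nu]$ in logarithmic measure. Let $J$ and $R$ tend to infinity. ∎

## 4. Three-point correlations

**Proof of Corollary 4.** Suppose $g_1$ is the non-pretentious function.

Every periodic function is a linear combination of $1$-bounded multiplicative functions. By the Chinese remainder theorem, it suffices to check this for $1_{p^v\mid n}$ and for $1_{p^u\Vert n}\chi(n/p^u)$, where $\chi$ is a character modulo a power of $p$. For $u=0$ the latter is $\chi$. Otherwise, adding $1_{p\nmid n}$ or $\chi(n)$, respectively, produces a multiplicative function. We may therefore absorb $\phi$ into $g_2$ and assume $\phi=1$.

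Pass to any subsequence along which all the limits $c(a)$ in (B) exist. We must show $c(1)=0$. For finitely supported $F_j:\mathbb Z\to\mathbb C$,
$$\Big|\sum_{n,a}e(\beta a)\prod_jF_j(n+ab_j)\Big|\le\|\widehat F_1\|_\infty\|F_2\|_{\ell^2}\|F_3\|_{\ell^2}.$$
Indeed, $e(\beta a)$ can be absorbed by modulating $F_2$ and $F_3$. The sum is then the Haar integral of $\prod_j\widehat F_j(\alpha_j)$ over the subgroup $\sum\alpha_j=\sum b_j\alpha_j=0$ of $(\mathbb R/\mathbb Z)^3$. Each coordinate is uniformly distributed on this subgroup, so Cauchy–Schwarz gives the bound.

Take $F_j=g_j1_{(x,x+H]}$ and average logarithmically over $x$. With $b=\max b_j-\min b_j$, Theorem 3 gives
$$\sum_a(H-b|a|)_+\,c(a)e(\beta a)=o(H^2)\qquad(H\to\infty)$$
for every $\beta$. By (B), $c$ is uniformly almost periodic. All its Fourier coefficients vanish, so $c=0$. ∎

A non-pretentious function can imitate different functions $n^{it}$ at different scales [MRT1]. As noted in [CMT], this makes it difficult to choose scales suitable for several functions at once. The next lemma does so for three functions.

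**Lemma 10.** *There is a sequence $Y_\nu\to\infty$ such that*
$$\mathbb E^{\log}_{n\le Y_\nu}\prod_{j=1}^3f_j(n+b_j)^{m_j}\to0$$
*for every $m\in\mathbb Z^3$ for which some $f_j^{m_j}$ is not pretentious.*

*Proof.* Let $v_j$ be the class of $f_j$ in the quotient of $\mathcal M$ by the subgroup of functions having a pretentious positive power. This quotient is torsion-free, and we write it additively. Unless all $v_j$ vanish, choose an index $*$ with $v_*\ne0$ such that:

(†) If $\sum m_jv_j=0$ and not all terms vanish, then some nonzero term is rationally proportional to $v_*$.

If the nonzero $v_j$ are independent, or are all proportional, any choice works. Otherwise all three are nonzero and have rank two. Their relation is then unique up to scaling, and we choose $*$ in its support.

*First choice of scales.* Given any $C_\nu$, there are arbitrarily large $X_\nu$ with
$$\mathbb D(f_*^m,\chi n^{it};X_\nu)>\nu\qquad(0<|m|\le\nu,\ \chi\text{ of modulus}\le\nu,\ |t|\le X_\nu^{C_\nu}). \tag{15}$$
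The argument is Elliott's (see [CMT]). If the claim failed, $g=f_*^{\nu!}$ would be at bounded distance from some $\chi_kn^{it_k}$ at every large scale $2^{2^k}$. By (C), $\chi_{k+1}\overline{\chi_k}$ is principal and $t_{k+1}-t_k\ll2^{-k}$. So $t_k=t+O(2^{-k})$ for some $t$, and $g$ is pretentious, a contradiction. If all $v_j$ vanish, we omit (15).

*Second choice of scales.* For $\nu\ge3$, put $Z_r=X_\nu^{\nu^r}$ for $0\le r\le R_\nu$, and take $C_\nu=\nu^{R_\nu}$. Consider the triples $(g,\chi,B)$, where $g=f_j^m$ with $|m|\le\nu$, the modulus of $\chi$ is at most $\nu$, and $B\in\{1,\dots,\nu\}$. Call $r\ge1$ *close* for this triple if $\mathbb D(g,\chi n^{it};Z_r)\le B$ for some $|t|\le Z_r^2$.

If there are close indices, let $r_-$ be the first one and let $t$ be a witness for the last one. By (C), $|t|\le Z_{r_-}^2+1$ when $X_\nu$ is large. Thus all but at most $2+\nu^3$ close indices $r$ satisfy
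$$|t|\le Z_{r-1},\qquad\mathbb D(g,\chi n^{it};Z_r)\le B,\qquad\sum_{Z_{r-1}<p\le Z_r}\frac{1-\Re g(p)\overline{\chi(p)}p^{-it}}p\le\frac1\nu. \tag{16}$$
Take $R_\nu$ larger than the total number of exceptions, which is bounded in terms of $\nu$ alone. Choose $r$ exceptional for no triple. Put $Y=Y_\nu=Z_r$ and $y=Z_{r-1}=Y^{1/\nu}$.

*Verification.* Put $g_j=f_j^{m_j}$, and suppose the correlation stays away from zero along a subsequence. By Corollary 4, after passing to a further subsequence, there are fixed $\chi_j$ and $B$ for which $r$ is close for each $(g_j,\chi_j,B)$. So (16) holds with some $t=u_j=u_j(\nu)$.

Define $\tilde g_j\in\mathcal M$ by $\tilde g_j(p)=g_j(p)p^{-iu_j}$ for $p\le y$, and $\tilde g_j(p)=\chi_j(p)$ for $p>y$. By (16) and Cauchy–Schwarz,
$$\mathbb E^{\log}_{n\le Y}|g_j(n)-\tilde g_j(n)n^{iu_j}|\ll\sum_{y<p\le Y}\frac{|g_j(p)-\chi_j(p)p^{iu_j}|}p\ll\Big(\frac{\log\nu}\nu\Big)^{1/2}.$$

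Let $\Psi(n)=\prod_j\tilde g_j(n+b_j)$, and let $N$ be a fixed multiple of $6$ and of the moduli. Then $\Psi(n)$ is determined by the $y$-smooth parts $d_j$ of $n+b_j$ and by $n$ modulo $Nd_1d_2d_3$. These data partition the integers into cells.

Since $\log d_j$ has mean $O(\log y)$, the cells with all $d_j\le y^{\sqrt\nu/10}$ have total density $1-O(\nu^{-1/2})$. By the fundamental lemma of the sieve in dimension three, each such cell occurs with $1+o(1)$ times its density in every interval of length $y^{\sqrt\nu}$. Hence $\Psi$ has the same mean, up to $o(1)$, on all such intervals.

Put $u=u_1+u_2+u_3$, so $|u|\le3y$. For $n>y^{2\sqrt\nu}=Y^{o(1)}$, we have $\prod_j(n+b_j)^{iu_j}=n^{iu}+o(1)$. Moreover $n^{iu-1}$ is constant on these intervals up to a factor $1+o(1)$. The correlation is therefore
$$O\big((1+|u|\log Y)^{-1}\big)+o(1).$$
So $u\ll1/\log Y$, and $\mathbb D(g_1g_2g_3,\chi_1\chi_2\chi_3;Y)\ll1$. Thus $g_1g_2g_3$ is pretentious, and $\sum m_jv_j=0$.

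If some $m_jv_j\ne0$, then by (†) some $g_j^af_*^{-a'}$ with $aa'\ne0$ is pretentious. Together with (16), this contradicts (15).

So each $g_j$ has a power $g_j^a$, $a\ge1$, pretending to be some $\chi n^{it}$. By (C), $u_j=t/a+O(1/\log Y)$. Then (16) shows that every $g_j$ is pretentious, contrary to the hypothesis. ∎

## 5. The orbit theorems

**Proof of Theorem 2.** Since $f_j(n+b_j)^{k_j}=\rho_j(n+b_j)n^{it_j}+o(1)$, every limit point lies in $\Lambda$.

For the converse, pass to a subsequence of the scales in Lemma 10 along which the logarithmic distribution of $\xi(n)$ converges to a measure $\mathfrak m$. It suffices to show that $\Lambda\subseteq\operatorname{supp}\mathfrak m$. The points $w$ satisfying
$$w_j^{k_j}=\rho_j(n_0+b_j)x_0^{it_j}\qquad(j=1,2,3)$$
for some $n_0,x_0$ are dense in $\Lambda$. Fix such a point and $\varepsilon>0$.

Define $l_j\ge0$ by $\{m:f_j^m\text{ is pretentious}\}=l_j\mathbb Z$. By Lemma 10, $\mathfrak m$ is invariant under the group $\{z:z_j^{l_j}=1\text{ for all }j\}$. So it is enough to find a set of positive upper logarithmic density along $(Y_\nu)$ on which
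$$f_j(n+b_j)^{l_j}=w_j^{l_j}+O(\varepsilon)\qquad(j=1,2,3). \tag{17}$$
Indices with $l_j=0$ impose no condition. We omit them, taking $q_j=1$ below.

Write $f_j(n)^{l_j}=h_j(n)n^{i\tau_j}$, where for large $p$
$$h_j(p)=\chi_j(p)e^{i\vartheta_j(p)},\qquad|\vartheta_j(p)|\le\pi,\qquad\sum_p\vartheta_j(p)^2/p<\infty.$$
Put $s_j=k_j/l_j$, a nonnegative integer. By (C), $t_j=s_j\tau_j$ and $\rho_j=h_j^{s_j}$. Hence
$$w_j^{l_j}=\zeta_jh_j(n_0+b_j)x_0^{i\tau_j}\qquad\text{with }\zeta_j^{s_j}=1.$$
If $s_j\ne0$, then $\vartheta_j$ takes finitely many values, so $\sum|\vartheta_j(p)|/p<\infty$.

By the Kronecker–Weyl theorem, the integers satisfying $|n^{i\tau_j}-x_0^{i\tau_j}|<\varepsilon$ for all $j$ have relative lower logarithmic density at least some $c>0$ in every arithmetic progression. Here $c$ does not depend on the progression.

Choose an integer $N$ exceeding all $n_0+b_j$ and all the moduli. Take it so large that $1/N+\sum_{p>N}\vartheta_j(p)^2/p$ is sufficiently small compared with $c\varepsilon^2$, and that $\sum_{p>N}|\vartheta_j(p)|/p<\varepsilon$ whenever $s_j\ne0$. Put $W=N!$. After passing to a subsequence,
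$$\exp\Big(i\sum_{N<p\le Y_\nu}\vartheta_j(p)/p\Big)\to\gamma_j.$$

We use a version of the rotation trick of [KMPT]. We claim that there are pairwise coprime integers $q_j$ with
$$q_j\equiv1\pmod W,\qquad\sum_{p\mid q_j}1/p<\varepsilon,\qquad|h_j(q_j)\gamma_j-\zeta_j|\le\varepsilon. \tag{18}$$

If $s_j=0$, no positive power of $h_j$ equals $1$ at all large primes. So there are arbitrarily large $p$ for which $h_j(p)^{\varphi(W)}$ has order greater than $10/\varepsilon$, possibly infinite. A suitable power of $p^{\varphi(W)}$ serves as $q_j$.

If $s_j\ne0$, then $|\gamma_j-1|\le\varepsilon$. Let $\Gamma\le\mathbb T\times(\mathbb Z/W\mathbb Z)^\times$ be the finite group generated by the values of $(h_j(p),p\bmod W)$ that occur infinitely often. If a character $(z,a)\mapsto z^m\chi(a)$ is trivial on $\Gamma$, then $f_j^{l_jm}$ is exact, so $s_j\mid m$. By duality, $(\zeta_j,1)\in\Gamma$. A product of arbitrarily large primes therefore serves as $q_j$. This proves (18).

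Restrict $n$ to the progression
$$n\equiv n_0\pmod{W\textstyle\prod_j(n_0+b_j)},\qquad n\equiv-b_j\pmod{q_j}\quad\text{for all }j.$$
Then $n+b_j=(n_0+b_j)q_jr_j$, where $r_j\equiv1\pmod W$ runs through a reduced residue class to a fixed modulus $Q_j$. The prime factors of $Q_j$ exceeding $N$ divide $q_1q_2q_3$. Also
$$h_j(r_j)=\exp\Big(i\sum_{p>N}v_p(r_j)\vartheta_j(p)\Big),$$
where $v_p$ is the $p$-adic valuation.

Apply the Turán–Kubilius inequality in this fixed progression, as in [KMPT, Lemma 2.5]. For $n\le x$, the mean square distance of the last sum from $\sum_{N<p\le x,\,p\nmid Q_j}\vartheta_j(p)/p$ is
$$O\Big(1/N+\sum_{p>N}\vartheta_j(p)^2/p\Big)+o(1),$$
with an absolute implied constant. For fixed $\delta>0$, Cauchy–Schwarz shows that the centring sum varies by $o(1)$ over $x\in[Y_\nu^\delta,Y_\nu]$. Hence $h_j(r_j)=\gamma_j+O(\varepsilon)$ for all $j$, outside a set of relative upper logarithmic density less than $c/2$ along $(Y_\nu)$.

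On a set of relative lower logarithmic density at least $c/2$ along $(Y_\nu)$, we thus have
$$f_j(n+b_j)^{l_j}=h_j(n_0+b_j)h_j(q_j)\gamma_jx_0^{i\tau_j}+O(\varepsilon).$$
By (18), this is (17). ∎

**Proof of Theorem 1.** Clearly (2) implies (1).

Suppose there is an obstruction. For each $p\in S$, all but at most one of the valuations $v_p(n+b_j)$ are bounded independently of $n$. So for each $n$ there is $I'\subseteq I$, with $|I'|\ge|I|-|S|$, such that
$$f_j(n+b_j)^k=c_jn^{iu_j}+o(1)\qquad(j\in I'),$$
where the $c_j$ lie in a fixed finite set. The $u_j$ with $j\in I'$ are rationally dependent. All limit points therefore lie in a finite union of cosets of proper closed subgroups of $\mathbb T^3$. Thus (1) implies (3).

Now assume (3), and put $E=\{j:k_j\ne0\}$. By Theorem 2, it suffices to show that $\Sigma$ projects onto $\mathbb T^E$.

For $j\in E$, let $S_j$ be the finite set of primes at which $\rho_j$ is not a root of unity. For a suitable $k$, we have $f_j(p)^k=p^{ikt_j/k_j}$ for all $j\in E$ and $p\notin S_j$. So (3) gives
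$$\Big|\bigcup_{j\in I}S_j\Big|+\dim_{\mathbb Q}\langle t_j:j\in I\rangle\ge|I|\qquad(I\subseteq E).$$
Rado's theorem [R] says that finitely many sets of vectors have linearly independent representatives if any $r$ of the sets together span a space of dimension at least $r$. Apply it to the sets $S_j\cup\{t_j\}$, in the direct sum of $\mathbb R$ and the $\mathbb Q$-vector space with the primes as a basis. We obtain a partition $E=E_1\sqcup E_2$, with $(t_j)_{j\in E_1}$ rationally independent, and distinct primes $p_j\in S_j$ for $j\in E_2$.

Choose $W$ such that each $\rho_j$ is a character modulo $W$ on the integers coprime to $W$. For $j\in E_2$, let $a_j$ be a large multiple of $\varphi(W)$, and require $n+b_j\equiv p_j^{a_j}\pmod{p_j^{2a_j}}$. Require also $n\equiv1$ modulo a fixed high power of every other prime dividing $W$.

Apart from the factor $p_j^{a_j}$, the part of $n+b_j$ composed of primes dividing $W$ is then fixed. So is the class modulo $W$ of the remaining cofactor. Consequently
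$$\rho_j(n+b_j)=c_j\quad(j\in E_1),\qquad\rho_j(n+b_j)=c_j\rho_j(p_j)^{a_j}\quad(j\in E_2),$$
with constants $c_j$ independent of the exponents.

Given a target in $\mathbb T^E$, first choose $x$ by Kronecker's theorem to approximate its $E_1$-coordinates. Then choose each $a_j$ to approximate the corresponding $E_2$-coordinate, which is possible because $\rho_j(p_j)$ has infinite order. Hence $\Lambda=\mathbb T^3$, and (2) follows. ∎

## 6. Four functions

**Proposition 11.** *There are $g_0,g_1\in\mathcal M$, neither having an exact positive power, such that*
$$\big(g_0(n),g_0(n+1),g_1(n+2),g_1(n+3)\big)$$
*visits the open set $\{|z_1-z_2|>1,\ |z_3-z_4|>1\}$ with natural density zero.*

*Proof.* We interlace two copies of the construction in [MRT1]. Start with $x_0=2$, $t_0=0$ and $g_1(2)=1$. Once $x_1$ has been chosen, put $g_0(p)=1$ for $p\le x_1$.

At step $m\ge1$, the function $g=g_{m\bmod2}$ has been defined on the primes up to $x_{m-1}$. By Kronecker's theorem, choose $t_m>t_{m-1}+1$ with
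$$\sum_{p\le x_{m-1}}|g(p)-p^{it_m}|\le1/m.$$
Choose $x_m>\max(mt_m,4x_{m-1})$. Put $g(p)=p^{it_m}$ for $x_{m-1}<p\le x_{m+1}$, where $x_{m+1}$ is chosen at the next step.

For $x_m\le x\le x_{m+1}$, we have $\sum_{n\le x}|g(n)-n^{it_m}|\le x/m$. Hence
$$\sum_{n\le x}|g(n+1)-g(n)|\ll\frac xm+\sum_{n\le x}\min(1,t_m/n)\ll\frac{x\log(2m)}m.$$
At every large scale, one of the two inequalities defining the open set therefore holds for only $o(x)$ integers.

If $g_0$ or $g_1$ had an exact positive power, some power $g^k$ would equal $p^{iu}$ at all large primes. For infinitely many $m$, we would then have $p^{i(kt_m-u)}=1$ at two distinct primes. This forces $kt_m=u$, which is impossible because the $t_m$ are distinct. ∎

These four functions have no obstruction. Thus three is the largest number of functions for which (2) and (3) in Theorem 1 are equivalent. We make no claim about mere topological density for four or more functions.
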